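# Glauber dynamics in the continuum: boundary conditions and the Lifshitz law

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the mixing time of the Glauber dynamics, up to a logarithmic factor, for a Euclidean model at phase coexistence with a pure boundary condition, in every dimension $d\ge 2$. Specifically, for the low-temperature Widom–Rowlinson model in a cube of side $L$ with vapor boundary, the mixing time is at most $CL^2$ and at least $cL^2/(\log L)^{1/(d-1)}$. This is the time scale predicted by motion by mean curvature. We also show that local autocorrelations decay at least as fast as a stretched exponential, uniformly in the volume. The upper bound comes from comparing the dynamics with a slightly supersaturated Gibbs distribution that slides through the cube at a speed of order $1/L$. The method uses continuous translation invariance and does not cover the Ising model on the lattice.

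## 1 Introduction

This paper is about the time a Glauber dynamics needs to reach equilibrium when two phases coexist and the boundary condition selects one of them. We work with the Widom–Rowlinson model, the standard continuum counterpart of the Ising model.

The question originates with the Ising model in a cube of side $L$ in $\mathbb Z^d$, at low temperature and zero field. With a free boundary, there is a bottleneck between the two phases, and the mixing time is exponential in $L^{d-1}$. A $(+)$-boundary should remove the bottleneck, since a droplet of the $(-)$-phase is expected to shrink by mean curvature. Its surface moves at speed about $1/L$ and must travel a distance $L$, so it should vanish in time of order $L^2$. This prediction is the *Lifshitz law* [18, 14].

Martinelli, Sinclair and Weitz [21] took this prediction, in the form of a mixing time $L^2\log L$, as the motivation for their work. They proved its analog on regular trees, where the boundary is as large as the volume and the mixing time is logarithmic.

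Progress in Euclidean geometry has been slow.

- For $d=2$, the upper bound was lowered to $\exp(L^\varepsilon)$ by Martinelli and Toninelli [22], and then to $L^{O(\log L)}$ by Lubetzky, Martinelli, Sly and Toninelli [19]. Ganguly and Gheissari [10] recently obtained a polynomial bound.
- For $d\ge3$, the best published upper bound known to us is $\exp(O(L^{d-2}\log^2L))$; see [25].
- At zero temperature, the order $L^2$ is known for $d=2$ [9], and up to logarithms for $d=3$ [5]. For $d\ge4$ it is known as an upper bound, again up to logarithms [17].
- At positive temperature, Bodineau and Martinelli [4] showed that the log-Sobolev constant is at most $L^{-2}$, up to logarithms.

We know of no published upper bound with exponent 2 at positive temperature, in any dimension, for a model with two coexisting bulk phases. Here we prove such a bound for the Widom–Rowlinson model, in all dimensions and with no logarithmic loss. We do not prove the conjecture for the lattice Ising model. Section 6 explains the obstacle.

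### 1.1 The Widom–Rowlinson model

A configuration is a finite set $\omega$ of particles in $\Lambda=[0,L]^d$. Let $N(\omega)$ be the number of particles, $B(x)$ the closed unit ball around $x$, and $U(\omega)=\bigcup_{x\in\omega}B(x)$. We write $|\cdot|$ for volume. The Gibbs distribution of Widom and Rowlinson [28] gives $\omega$ the weight
$$z^{N(\omega)}\,e^{-\lambda|U(\omega)|},$$
where $z$ is the activity and $\lambda$ is the inverse temperature. The interaction is attractive, since overlapping balls cover less volume.

The line $z=\lambda$ plays the role of zero field. On it the model has a hidden two-color symmetry, and for large $\lambda$ a dense liquid and a dilute vapor coexist [24, 6]. Allowing no particles outside $\Lambda$ selects the vapor. This *vapor boundary* is the analog of the $(+)$-boundary. We write $\mu$ for the resulting distribution at $z=\lambda$.

In the Glauber dynamics, each particle dies at rate 1, and particles are born in $\Lambda$ with intensity
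$$z\exp\big(-\lambda|B(x)\setminus U(\omega)|\big)\,dx .$$
Such birth-and-death dynamics go back to Preston [23]. For repulsive gases at low activity they have a uniform spectral gap [3]. The critical droplet of the present model in the plane is studied in [12].

Let $P_t$ be the semigroup at $z=\lambda$. The number of particles is unbounded, so some restriction on the initial state is needed. We set
$$T_{\rm mix}(L)=\inf\Big\{t:\ \sup_{N(\eta)\le e^{L}}\|P_t(\eta,\cdot)-\mu\|_{\rm TV}\le \tfrac14\Big\}.$$

### 1.2 Main results and techniques

Our first result is the Lifshitz law.

**Theorem 1.1.** *For every $d\ge2$ there is $\lambda_0$ with the following property. For each $\lambda\ge\lambda_0$ there are constants $c,C>0$ such that, for all large $L$,*
$$\frac{c\,L^2}{(\log L)^{1/(d-1)}}\ \le\ T_{\rm mix}(L)\ \le\ C\,L^2 .$$

**Remark.** In terms of the volume $n=L^d$, the upper bound is $O(n^{2/d})$. The prediction in [21] for the Ising model was $n^{2/d}\log n$.

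Our second result concerns relaxation inside the pure phase.

**Theorem 1.2.** *In the same situation, let $(X_t)$ be the stationary dynamics. Let $f$ depend only on the particles in a unit cube, with $|f|\le1$. Then, for all large $L$ and all $t\ge0$,*
$$|P_tf(\emptyset)-\mu(f)|+|{\rm Cov}(f(X_0),f(X_t))|\ \le\ Ce^{-ct^{1/3}},$$
*where $c,C$ do not depend on $L$.*

**Remark.** The exponent $1/3$ is not expected to be sharp. Huse and Fisher [14] predict $1/2$ for $d=2$ and exponential decay for $d\ge3$.

The main idea is as follows. Raise the activity by a factor $e^h$, with $h$ a small multiple of $1/L$. Consider the Gibbs distribution in a tube that contains $\Lambda$ and has vapor walls and one liquid end. Away from that end the tube still contains vapor, because surface tension outweighs the supersaturation.

Now slide this distribution along the tube at speed $v$. We show that the sliding can be expressed through births and deaths alone, at the price of changing the birth rates by a relative amount $O(v)$. If $v$ is a small multiple of $h$, the factor $e^h$ absorbs this change. The sliding distribution is then an upper barrier for the true dynamics, and it carries the liquid out of $\Lambda$ in time $O(L/h)=O(L^2)$.

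The barrier is an exact Gibbs distribution at every moment. We therefore need no information on interface fluctuations or local equilibrium. One Peierls estimate is enough.

After the liquid has left, the law still differs from $\mu$ by the small supersaturation. We remove this error locally, using a polynomial mixing bound in cubes of logarithmic size. That bound follows from the same barrier with a much smaller $h$.

Several ingredients have predecessors.

- The comparison is in the spirit of the sliding method for elliptic equations [1] and of the moving barriers in [5, 17].
- Event-chain Monte Carlo [2] also uses translation invariance to build irreversible dynamics that preserve a Gibbs distribution.
- Deducing an $L^1$ bound from a one-sided pointwise bound is familiar from work on autocorrelations in the $(+)$-phase (compare [22]).
- Annealing through warm starts is a standard device; see [13].
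- The lower bound combines a block test function like that of [4] with the decomposition of Lyons and Zheng [20].

Section 2 sets up notation and the monotone coupling. Section 3 reduces the upper bounds to a static condition, which Section 4 verifies at low temperature. Section 5 proves the lower bound. Section 6 discusses other models, and Section 7 contains two deferred proofs.

## 2 Preliminaries

The letters $C,c$ denote positive constants that may change from line to line. They depend on $d$ and $\lambda$, and in Section 3 also on the constants in Definition 3.1.

### 2.1 Gibbs distributions

For $D\subseteq\mathbb R^d$, let $\Pi_D$ be the measure on finite subsets of $D$ given by
$$\int F\,d\Pi_D=\sum_{n\ge0}\frac1{n!}\int_{D^n}F(\{x^1,\dots,x^n\})\,dx^1\cdots dx^n .$$
It satisfies the Mecke identity
$$\int\sum_{x\in\omega}F(x,\omega)\,\Pi_D(d\omega)=\int\!\!\int_DF(x,\omega\cup x)\,dx\,\Pi_D(d\omega).\tag{1}$$

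For bounded $D$, a set $K\subseteq\mathbb R^d$ and $z\ge0$, define the probability distribution
$$\mu^z_{D,K}(d\omega)\ \propto\ z^{N(\omega)}e^{-\lambda|U(\omega)\cap K|}\,\Pi_D(d\omega).$$
The complement of $K$ is treated as already covered, so it acts as a liquid boundary. We omit $K$ when $K=\mathbb R^d$. The choice $K=\emptyset$ gives the Poisson process $\pi_D^z$ of intensity $z$.

Adding a particle at $x\in D$ multiplies the weight by
$$b^z_K(x,\omega)=z\exp\big(-\lambda|(B(x)\cap K)\setminus U(\omega)|\big).$$
When $D=\Lambda$ we omit it, and we omit $z$ when $z=\lambda$. Thus $\mu=\mu^\lambda_\Lambda$ and $\pi=\pi^\lambda_\Lambda$.

Configurations are ordered by inclusion, and $\preceq$ denotes stochastic domination. Let $\mathcal I$ be the class of measurable increasing functions with values in $[0,1]$. A function of configurations in $\Lambda$ is extended to all configurations by $f(\omega)=f(\omega\cap\Lambda)$. A *cluster* of $\omega$ is a connected component of the graph that joins particles at distance at most 2. For $p\in\Lambda$ we put
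$$V_r(p)=\Lambda\cap(p+[-r,r]^d).$$

We use three basic properties.

**(i) Monotonicity.** If $z\le z'$, $D\subseteq D'$ and $K\supseteq K'$, then $\mu^z_{D,K}\preceq\mu^{z'}_{D',K'}$. This follows from the coupling in Section 2.2. In particular, $\mu^z_{D,K}\preceq\pi^z_D$.

**(ii) Change of activity.** For $f\ge0$ and $h\ge0$,
$$\mu_D^{ze^h}(f)\le\mu_D^z(fe^{hN}),\qquad \mu^z_D(e^{hN})\le\exp\big(z|D|(e^h-1)\big).\tag{2}$$
The first inequality holds because the partition function increases with $z$. The second follows from (i).

**(iii) Two colors.** Let $K'\subseteq K$ be bounded and contain every point of $K$ within distance 1 of $D$. Consider a red configuration $\omega\subset D$ and a blue configuration $\omega'\subset K'$, with weight
$$z^{N(\omega)}\lambda^{N(\omega')}\,\mathbf 1\{{\rm dist}(\omega,\omega')>1\}$$
with respect to $\Pi_D\otimes\Pi_{K'}$. Then $\omega$ has law $\mu^z_{D,K}$. Given $\omega$, the blue particles form a Poisson process of intensity $\lambda$ on $K'\setminus U(\omega)$.

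Join the particles of $\omega\cup\omega'$ that are at distance at most 1, and call the resulting classes *components*. The constraint says exactly that every component has a single color. Integrating against $\Pi_D\otimes\Pi_{K'}$ is the same as integrating the uncolored configuration against $\Pi_{D\cup K'}$ and summing over its colorings with red in $D$ and blue in $K'$.

### 2.2 The Glauber dynamics

Write $\nabla_xf(\omega)=f(\omega\cup x)-f(\omega)$. The generator associated with $\mu^z_{D,K}$ is
$$\mathcal Lf(\omega)=\int_Db^z_K(x,\omega)\nabla_xf(\omega)\,dx-\sum_{x\in\omega}\nabla_xf(\omega\setminus x).$$
The process is ergodic, and it is reversible by (1). We write $P_t^z$ for the semigroup associated with $\mu^z$.

We couple all these processes as in [16]. Take a Poisson process of *proposals* $(x,s,u)\in\mathbb R^d\times(0,\infty)^2$ of unit intensity, each with an independent exponential lifetime of mean 1. At time $s$, a particle with that lifetime is born at $x$ if $x\in D$ and $u$ is at most the current birth rate at $x$. Initial particles also receive exponential lifetimes, shared by all the processes that contain them.

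The birth rate increases with $\omega$, $z$ and $D$, and decreases with $K$. The coupling therefore preserves all the corresponding inclusions. In particular, for $f\in\mathcal I$:

- $P^z_tf$ belongs to $\mathcal I$ and increases with $z$;
- $P_t^zf(\emptyset)$ is nondecreasing in $t$;
- $\pi^z(P_t^zf)$ is nonincreasing in $t$.

Once the initial particles have died, the configuration is contained in the set of living proposals with $u\le z$. This set is Poisson with intensity at most $z$. Hence
$$P^z_tf(\eta)\le\pi^z(f)+N(\eta)e^{-t}\qquad(f\in\mathcal I).\tag{3}$$

Let $X^\eta_t$ be the process in $\Lambda$ with $z=\lambda$, started from $\eta$. Let $X^\pi_t$ be the one started from an independent sample of $\pi$. Define
$$\Delta_L(t)=\mathbb P(X_t^\pi\ne X_t^\emptyset),$$
which is nonincreasing in $t$. If the initial particles have died by time $s$, then from that time on a process is sandwiched between copies of $X^\emptyset$ and $X^\pi$. Thus
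$$\mathbb P(X^\eta_{s+t}\ne X^{\eta'}_{s+t})\le\big(N(\eta)+N(\eta')\big)e^{-s}+\Delta_L(t).\tag{4}$$
Taking $s=2L$ and $\eta'\sim\mu$, we get, for large $L$,
$$\Delta_L(t)\le\tfrac18\quad\Longrightarrow\quad T_{\rm mix}(L)\le t+2L.\tag{5}$$

We need three routine lemmas.

**Lemma 2.1.** *Let $X\subseteq Y$ be random configurations in $\Lambda$, with the law of $Y$ dominated by $\pi$. Suppose that $\mathbb Ef(Y)\le\mathbb Ef(X)+\varepsilon$ for every $f\in\mathcal I$ that depends only on $V_1(p)$. Then $X$ and $Y$ differ in $V_1(p)$ with probability at most $C\sqrt\varepsilon$. If the hypothesis holds for every $p$, then $\mathbb P(X\ne Y)\le CL^d\sqrt\varepsilon$.*

**Proof.** Let $f_k$ be the indicator that $V_1(p)$ contains at least $k$ particles. The probability of differing in $V_1(p)$ is at most
$$\sum_{k\ge1}\big(\mathbb Ef_k(Y)-\mathbb Ef_k(X)\big)\le\sum_{k\ge1}\sqrt{\varepsilon\,\pi(f_k)}\le C\sqrt\varepsilon .$$
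A union bound gives the second statement. ∎

**Lemma 2.2.** *Suppose $\Delta_L(t_1)\le\frac18$ and $e^{t_1}\ge\max\{4,32\lambda L^d\}$. Then $\mu(f)-P_tf(\emptyset)\le4\cdot2^{-t/(2t_1)}$ for all $f\in\mathcal I$ and $t\ge0$.*

**Lemma 2.3.** *If $r\ge C(t+1)$, then for all $\omega$ and $p$, the processes started from $\omega$ and from $\omega\cap V_r(p)$ differ in $V_1(p)$ at time $t$ with probability at most $e^{-cr}$.*

The last two lemmas are proved in Section 7.

## 3 A static condition for mixing in time $O(L^2)$

Given $M\ge2$, define
$$D=[0,(M+2)L]\times[0,L]^{d-1},\qquad K=\{y:y_1\le ML\},\qquad \nu^z=\mu^z_{D,K}.$$
Thus $\nu^z$ is the Gibbs distribution in a tube with vapor walls and one liquid end. Let $\mathcal A_{p,r}$ be the increasing event that some cluster has a particle in $B(p)$ and a particle at distance at least $r$ from $p$.

**Definition 3.1 (Cluster decay).** *Cluster decay holds at $\lambda$ if there are constants $M\ge2$, $h_0\in(0,1]$ and $C,c>0$ such that, for all large $L$, all $p\in\Lambda$ and all $1\le r\le L$,*
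$$\nu^z(\mathcal A_{p,r})\le Ce^{-cr}\qquad\text{at } z=\lambda e^{h_0/L}.$$

By monotonicity, the bound then holds for all smaller $z$, and also for $\mu$. The condition says that the walls keep the tube in the vapor phase against a supersaturation of order $1/L$.

**Theorem 3.2.** *If cluster decay holds at $\lambda$, then $\Delta_L(CL^2)\le\frac18$ for all large $L$. Hence $T_{\rm mix}(L)=O(L^2)$. Moreover, the conclusion of Theorem 1.2 holds.*

### 3.1 The sliding barrier

The next theorem is the main step. It holds at every temperature and does not use cluster decay. Let $\kappa$ be the volume of the unit ball in $\mathbb R^{d-1}$, and set
$$T(h)=\frac{\lambda\kappa\,(ML+1)}{1-e^{-h}} .$$

**Theorem 3.3.** *Let $L\ge1$, $z,h>0$ and $t\ge T(h)$. For every $f\in\mathcal I$ that depends only on $\Lambda$,*
$$\pi^z(P^z_tf)\le\nu^{ze^h}(f).$$

**Proof.** It suffices to treat $t=T:=T(h)$. Let $a:\mathbb R\to[0,ze^h]$ be Lipschitz, compactly supported, and equal to $ze^h$ on $[0,(M+2)L]$. Let $\Pi=\Pi_{\mathbb R\times[0,L]^{d-1}}$. This measure is invariant under translations in the direction $e_1$.

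For $0\le s\le ML+1$, let $\nu_s$ be the probability distribution whose density with respect to $\Pi$ is
$$\rho_s(\omega)=\rho_0(\omega+se_1)=\frac1Z\prod_{x\in\omega}a(x_1+s)\cdot e^{-\lambda|U(\omega)\cap K_s|},\qquad K_s=\{y_1\le ML-s\}.$$
For $x\in\Lambda$ we have $a(x_1+s)=ze^h$. Consequently
$$\rho_s(\omega\cup x)=\rho_s(\omega)\,b_s(x,\omega),\qquad\text{where } b_s=b^{ze^h}_{K_s}.\tag{6}$$
For $g\in\mathcal I$ depending only on $\Lambda$, put
$$I_s(g)=\nu_s\Big(\int_\Lambda b_s(x,\omega)\nabla_xg(\omega)\,dx\Big)\ \ge\ 0 .$$
We compare the effect of sliding and the effect of the dynamics with this one quantity.

*The effect of sliding.* On $n$-particle configurations, $\rho_0$ is compactly supported. It is Lipschitz in the first coordinate of each particle, with constant at most $C_a(ze^h)^n$. So $\partial_s\rho_s(\omega)$ is almost everywhere the sum of the derivatives in these coordinates, and we may differentiate under the integral. By (1), for almost every $s$,
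$$\partial_s\nu_s(g)=\int\!\!\int g(\omega\cup x)\,\partial_{x_1}\rho_s(\omega\cup x)\,dx\,\Pi(d\omega).$$
For each $\omega$ we have $\int\partial_{x_1}\rho_s(\omega\cup x)\,dx=0$. We may therefore replace $g(\omega\cup x)$ by $\nabla_xg(\omega)$, which vanishes for $x\notin\Lambda$. By (6),
$$\partial_s\nu_s(g)=\nu_s\Big(\int_\Lambda\partial_{x_1}b_s(x,\omega)\,\nabla_xg(\omega)\,dx\Big).\tag{7}$$

Since $|B(x+ue_1)\setminus B(x)|\le\kappa|u|$, the function $x_1\mapsto|B(x)\cap A|$ is $\kappa$-Lipschitz for every set $A$. Hence $|\partial_{x_1}b_s|\le\lambda\kappa\, b_s$. As $\nabla_xg\ge0$, (7) gives
$$|\partial_s\nu_s(g)|\le\lambda\kappa\,I_s(g).\tag{8}$$

*The effect of the dynamics.* Let $\mathcal L$ be the generator of $P_t^z$. By (1) and (6), the death term of $\mathcal Lg$ has $\nu_s$-expectation $-I_s(g)$. The birth rate of $\mathcal L$ satisfies $b^z(x,\omega\cap\Lambda)\le e^{-h}b_s(x,\omega)$. Therefore
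$$\nu_s(\mathcal Lg)\le-(1-e^{-h})\,I_s(g).\tag{9}$$

*Comparison.* Set
$$v=\frac{1-e^{-h}}{\lambda\kappa},\qquad s(t)=ML+1-vt,\qquad g_t=P^z_{T-t}f\in\mathcal I,$$
so that $s(T)=0$. We have $\partial_tg_t=-\mathcal Lg_t$ and $|\mathcal Lg_t|\le z|\Lambda|+N$. Thus $\Phi(t)=\nu_{s(t)}(g_t)$ is absolutely continuous. By (8) and (9), for almost every $t$,
$$\Phi'(t)\ \ge\ \big(-v\lambda\kappa+1-e^{-h}\big)\,I_{s(t)}(g_t)=0 .$$

At $t=0$ we have $K_{s(0)}=\{y_1\le-1\}$. The particles in $\Lambda$ then contribute nothing to $|U(\omega)\cap K_{s(0)}|$, so their law is $\pi^{ze^h}$. It follows that
$$\pi^z(P_T^zf)\le\pi^{ze^h}(P_T^zf)=\Phi(0)\le\Phi(T)=\nu_0(f).$$
Finally, let $a$ decrease to $ze^h\mathbf 1_{[0,(M+2)L]}$. By dominated convergence, $\nu_0(f)\to\nu^{ze^h}(f)$. ∎

### 3.2 Localization

For the rest of Section 3 we assume cluster decay and take $L$ large.

**Lemma 3.4.** *Let $z\le\lambda e^{h_0/L}$, and let $p\in\Lambda$ have $p_1\le L/2$. Let $2\le r\le L/2$, and let $f\in\mathcal I$ depend only on $V_{r/2}(p)$. Then*
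$$\mu^z(f)\le\nu^z(f)\le\mu^z_{V_r(p)}(f)+Ce^{-cr}.$$

**Proof.** The first inequality is monotonicity. For the second, write $V=V_r(p)$. Because $p_1+r\le L$, we have $V=D\cap(p+[-r,r]^d)$.

Let $\omega^{\rm out}$ be the union of the clusters that have a particle outside $V$, and let $\omega^{\rm in}=\omega\setminus\omega^{\rm out}$. The sets $U(\omega^{\rm in})$ and $U(\omega^{\rm out})$ are disjoint, and the first lies in $K$. The weight therefore factorizes. Given $\omega^{\rm out}$, the law of $\omega^{\rm in}$ is
$$\mu^z_{D'},\qquad D'=\{x\in V:{\rm dist}(x,\omega^{\rm out})>2\},$$
which is dominated by $\mu^z_V$.

We have $f(\omega)=f(\omega^{\rm in})$ unless $\omega^{\rm out}$ meets $V_{r/2}(p)$. Cover $V_{r/2}(p)$ by $Cr^d$ unit balls with centers $p'\in V_{r/2}(p)$. If $\omega^{\rm out}$ meets $V_{r/2}(p)$, then one of the events $\mathcal A_{p',r/2}$ occurs. Cluster decay bounds the probability of this by $Ce^{-cr}$. ∎

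**Corollary 3.5.** *Let $0<z\le\lambda$, $0<h\le h_0/L$, $2\le r\le L/2$ and $hr^d\le1$. Let $p\in\Lambda$, and let $f\in\mathcal I$ depend only on $V_{r/2}(p)$. For $t\ge T(h)$,*
$$\pi^z(P_t^zf)\le\mu^z(f)+Chr^d+Ce^{-cr},\tag{10}$$
$$\pi^z(P_t^zf)\le C\sqrt{\mu^z(f)}+Ce^{-cr}.\tag{11}$$

**Proof.** By the reflection $x_1\mapsto L-x_1$, we may assume $p_1\le L/2$. Let $V=V_r(p)$. Theorem 3.3, Lemma 3.4 and (2) give
$$\pi^z(P^z_tf)\le\mu_V^z(fe^{hN})+Ce^{-cr}.$$
For (10), use $fe^{hN}\le f+e^{hN}-1$. For (11), use Cauchy–Schwarz and $f^2\le f$. In both cases, conclude with (2) and $\mu_V^z(f)\le\mu^z(f)$. ∎

### 3.3 A polynomial bound

A very small $h$ makes the barrier slow but accurate. This gives a first bound on the coupling time.

**Proposition 3.6.** *For all large $L$, $\Delta_L(L^{10d+5})\le\frac18$.*

**Proof.** Put $\varepsilon=L^{-3d-1}$, $h=L^{-9d-3}$ and $T=T(h)\le CL^{9d+4}$.

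*Starting from above.* Let $0<z\le\lambda$. Couple the process started from $\pi^z$ with a stationary process started inside it. By (10) with $r=L/2$ and Lemma 2.1,
$$\|\pi^zP^z_T-\mu^z\|_{\rm TV}\le CL^d\sqrt{hL^d}\le\varepsilon.\tag{12}$$

*Warm starts.* Let $f\in\mathcal I$. By (3), applied to $P^z_Tf$, and by (12), every $\eta$ satisfies
$$P^z_{2T}f(\eta)-\mu^z(f)\le\varepsilon+N(\eta)e^{-T}.$$
The left side has mean zero under $\mu^z$, so its negative and positive parts have equal means. Hence
$$\mu^z\big[(\mu^z(f)-P^z_{2T}f)_+\big]\le\varepsilon+\lambda L^de^{-T}\le2\varepsilon.\tag{13}$$

*Starting from below.* Let $J=\lceil\lambda L^d\rceil$ and $z_j=j\lambda/J$, so that $\mu^{z_0}=\delta_\emptyset$. The logarithmic derivative in $z$ of the partition function is $\mu^z(N)/z\le L^d$. It follows that $d\mu^{z_j}/d\mu^{z_{j+1}}\le e$. By monotonicity in $z$ and (13), every $f\in\mathcal I$ satisfies
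$$\mu^{z_j}(P_{2T}f)\ge\mu^{z_j}(P^{z_{j+1}}_{2T}f)\ge\mu^{z_{j+1}}(f)-6\varepsilon .$$
Since $P_{2T}$ preserves $\mathcal I$, induction on $j$ gives
$$P_{2jT}f(\emptyset)\ge\mu^{z_j}(f)-6j\varepsilon\qquad(f\in\mathcal I).$$

Take $j=J$ and combine this with (12) at $z=\lambda$. Lemma 2.1 yields
$$\Delta_L(2JT)\le CL^d\sqrt{J\varepsilon}\le CL^{-1/2}.$$
Finally, $2JT\le L^{10d+5}$. ∎

We will use this bound in small cubes, through the following lemma.

**Lemma 3.7.** *Let $\ell\le L$ be large. Suppose $\Delta_\ell(t_1)\le\frac18$ with $t_1\ge\ell$. Let $f\in\mathcal I$ depend only on $V_1(p)$. Then, for every $\eta$ and $t$,*
$$P_tf(\eta)\ge\mu(f)-Ce^{-c\ell}-4\cdot2^{-t/(2t_1)}.\tag{14}$$
*If $\ell=L$, the term $Ce^{-c\ell}$ may be omitted.*

**Proof.** Choose a cube $W$ of side $\ell$ with $V_{\ell/2}(p)\subseteq W\subseteq\Lambda$. The process $X^\eta$ contains the dynamics in $W$ started from $\emptyset$. Lemma 2.2, applied in $W$, gives
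$$P_tf(\eta)\ge\mu_W(f)-4\cdot2^{-t/(2t_1)}.$$
By Lemma 3.4, after a reflection if necessary,
$$\mu_W(f)\ge\mu_{V_{\ell/2}(p)}(f)\ge\mu(f)-Ce^{-c\ell}.$$
If $\ell=L$, then $\mu_W=\mu$. ∎

### 3.4 Proof of Theorem 3.2

Set
$$\varepsilon=L^{-5d},\qquad t=(\log L)^{10d+7},\qquad r=(\log L)^{10d+8},\qquad h=h_0/L .$$
Then $T:=T(h)=O(L^2)$ and $hr^d\le1$. Fix $p\in\Lambda$ and a function $f\in\mathcal I$ that depends only on $V_1(p)$.

Apply Lemma 3.7 with $\ell$ a sufficiently large multiple of $\log L$ and $t_1=\ell^{10d+5}$, as Proposition 3.6 allows. This gives
$$P_tf(\eta)\ge\mu(f)-\varepsilon\qquad\text{for every }\eta.\tag{15}$$
Hence the function
$$g=\tfrac12\big(P_tf-\mu(f)+\varepsilon\big)$$
belongs to $\mathcal I$, and $\mu(g)=\varepsilon/2$.

Let $\tilde g(\omega)=g(\omega\cap V_{r/2}(p))$. By monotonicity and Lemma 2.3, $\tilde g\le g\le\tilde g+e^{-cr}$. Applying (11) to $\tilde g$, we obtain
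$$\pi(P_Tg)\le C\sqrt{\mu(g)}+Ce^{-cr}\le C\sqrt\varepsilon .$$
In terms of $f$, this says that
$$\pi(P_{T+t}f)\le\mu(f)+C\sqrt\varepsilon .$$
On the other hand, (15) gives $P_{T+t}f(\emptyset)\ge\mu(f)-\varepsilon$. Since $p$ and $f$ were arbitrary, Lemma 2.1 yields
$$\Delta_L(T+t)\le CL^d\varepsilon^{1/4}=CL^{-d/4}.$$
Thus $\Delta_L(CL^2)\le\frac18$, and $T_{\rm mix}(L)=O(L^2)$ by (5).

It remains to prove the conclusion of Theorem 1.2. We may assume that $t$ is large. By what we have just shown, Lemma 3.7 holds with $t_1=C\ell^2$. Taking $\ell=\min\{L,t^{1/3}\}$ gives
$$\mu(f)-P_tf(\emptyset)\le Ce^{-ct^{1/3}}$$
for every $f\in\mathcal I$ that depends only on $V_1(p)$.

By Lemma 2.1, the stationary process $X_t$ and the process $X_t^\emptyset$ differ in $V_1(p)$ with probability at most $Ce^{-ct^{1/3}}$. This bounds the first term in Theorem 1.2. It also bounds the covariance, because $X_t^\emptyset$ is independent of $X_0$. ∎

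## 4 Verifying cluster decay at low temperature

Together with Theorem 3.2, the next result proves the upper bound in Theorem 1.1 and all of Theorem 1.2.

**Theorem 4.1.** *Cluster decay holds for all $\lambda\ge\lambda_0(d)$.*

The proof is a Peierls argument in the two-color representation, in the tradition of [24, 6]. Two features need care. The activity is slightly off the symmetric line, and a contour may be attached to the liquid end of the tube. We deal with the second by cutting the contour where its cross-section is small compared with its surface.

Throughout this section, $h=h_0/L$ and $z=\lambda e^h\le2\lambda$. We use the two-color representation of $\nu^z$ with $K'=[-5,ML]\times[-5,L+5]^{d-1}$, and write $\mathbb P$ for its law.

Partition $\mathbb R^d$ into *cells* $\delta(i+[0,1)^d)$, $i\in\mathbb Z^d$, where $\delta=1/(10\sqrt d)$. Each cell has diameter $1/10$. Two cells are *adjacent* if they share a face. *Layer $t$* consists of the cells with $i_1=t$. We write $\#A$ for the number of cells in $A$, and we identify a set of cells with its union.

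Let $q$ be the number of cells within distance 2 of a given cell, and set
$$m=\lceil5/\delta\rceil,\qquad \epsilon=\frac1{16q},\qquad h_0=\frac{\delta}{32q}.$$

### 4.1 Contours and cuts

Call a cell *wet* if it meets an open ball of radius 2 centered at a red particle. The cells that meet any one such ball form a connected set.

Suppose that $\mathcal A_{p,r}$ occurs. Then the cell containing $p$ is wet, and a path of wet cells joins it to a point at distance at least $r$ from $p$.

For an integer $t\ge t_0:=\lceil3L/\delta\rceil$, define:

- $A_t^\circ$, the connected component of the cell of $p$ among the wet cells in layers $\le t$;
- $A_t$, the set $A_t^\circ$ with its holes filled, that is, the complement of the infinite component of its complement;
- $\gamma_t$, the set of cells of $A_t$ adjacent to a cell outside $A_t$;
- $a_t$, the number of cells of $A_t$ in layers $t-2m+1,\dots,t$.

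The sets $A_t$ increase with $t$, lie in layers $\le t$, and have diameter at least $r$. Also $\gamma_t\subseteq A_t^\circ$.

The set $\gamma_t$ determines $A_t$, and it is connected if touching cells count as neighbors [7, 26]. It follows that $\#\gamma_t\ge r$. It also follows that there are at most $C_d^{\,n}$ possibilities for $A_t$ with $\#\gamma_t=n$.

Every line of cells in the direction $e_2$ that meets $A_t$ also meets $\gamma_t$. Such a line contains at most $2L/\delta$ cells of $A_t$. Thus
$$\#A_t\le\frac{2L}{\delta}\,\#\gamma_t.\tag{16}$$

**Lemma 4.2.** *There is $M=M(d)$ such that, for large $L$, on the event $\mathcal A_{p,r}$ some $t\ge t_0$ with $(t+1)\delta\le ML$ satisfies $a_t\le\epsilon\,\#\gamma_t$.*

**Proof.** Let $t_j=t_0+2mj$, and let $J$ be the largest index with $(t_J+1)\delta\le ML$. Then $J\ge(M-4)L/11$. Put $v_j=\#A_{t_j}$.

Suppose the required inequality fails at $t_1,\dots,t_J$. By the Loomis–Whitney inequality, $\#\gamma_{t_j}\ge v_j^{(d-1)/d}$. Therefore
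$$v_j-v_{j-1}\ge a_{t_j}>\epsilon\,v_j^{(d-1)/d},$$
which implies $v_j^{1/d}-v_{j-1}^{1/d}\ge\epsilon/d$. Summing over $j$,
$$v_J^{1/d}\ge\frac{\epsilon(M-4)L}{11d}.$$
But $A_{t_J}\subseteq K'$, so $v_J^{1/d}\le2M^{1/d}L/\delta$. Since $d\ge2$, these bounds are incompatible for large $M$. ∎

Fix such a $t$. Write $A=A_t$, $\gamma=\gamma_t$ and $n=\#\gamma$. Let $S$ be the part of $A$ in layers $t-m+1,\dots,t$. Then $A\subseteq K'$ and $\#S\le\epsilon n$.

**Lemma 4.3.** *There is a set $\Gamma\subseteq A$ of cells, each within distance 2 of $\gamma$, with $n/(2q)\le\#\Gamma\le n$, such that:*

*(a) $\Gamma$ contains no particle of either color;*

*(b) every red particle within distance 1 of $\Gamma$ lies in $A\setminus S$;*

*(c) every red particle within distance 1 of a red particle in $A\setminus S$ lies in $A$.*

**Proof.** At least $n/2$ cells of $\gamma$ lie in layers $\le t-2m$. Let $Q$ be one of them. It is wet, and its neighbor outside $A$ is not wet.

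Choose a red particle $x$ with ${\rm dist}(x,Q)<2$, and a point $y$ in that neighbor. Then $2\le|x-y|<2.2$, and no red particle is at distance less than 2 from $y$. Let $Q'$ be the cell containing the point of the segment $[x,y]$ at distance $1/2$ from $x$.

Every point of $Q'$ is within $0.6$ of $x$, so $Q'$ contains no blue particle. Every point of $Q'$ is within $1.8$ of $y$, so $Q'$ contains no red particle. Moreover, $Q'$ is within distance 2 of $Q$.

Now consider the cells that meet the open ball of radius 2 around $x$. They are wet, they form a connected set containing $Q$, and they lie in layers $\le t-m$. Hence they belong to $A\setminus S$. They include $Q'$, and they cover every point within distance 1 of $Q'$.

Let $\Gamma$ be the set of all the cells $Q'$. Each arises from at most $q$ cells $Q$. This proves the size bounds, together with (a) and (b).

For (c), let $x\in A\setminus S$ be red. The cells that meet the open ball of radius 2 around $x$ are wet, connected, and in layers $\le t$. If one of them were outside $A$, there would be an adjacent pair among them with one cell in $\gamma\subseteq A_t^\circ$ and the other outside $A$. This contradicts the definition of $A_t^\circ$. ∎

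### 4.2 Proof of Theorem 4.1

Fix deterministic sets $A,S,\Gamma$ with the properties above. Let $E$ be the event that (a), (b) and (c) hold. We bound $\mathbb P(E)$ in three steps.

*Deleting.* Let $E_1$ be the event that $E$ holds and $S$ contains no red particle. Deleting the red particles in $S$ preserves the two-color constraint and maps $E$ into $E_1$. Integrating over the deleted particles gives
$$\mathbb P(E)\le e^{z|S|}\,\mathbb P(E_1).$$

*Recoloring.* On $E_1$, every red component that comes within distance 1 of $\Gamma$ lies in $A\subseteq K'$, by (b) and (c). Recolor these components blue. The result belongs to the event $E_2$ that $\Gamma$ contains no particle and no red particle is within distance 1 of $\Gamma$.

The uncolored configuration has not changed. Distinct components cannot share a cell, so at most $qn$ components come within distance 1 of $\Gamma$. The recoloring map is therefore at most $2^{qn}$-to-one. Each recolored particle changes the weight by a factor $\lambda/z=e^{-h}$. Hence
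$$\mathbb P(E_1)\le2^{qn}\,\mathbb E\big[\mathbf 1_{E_2}\,e^{hN(\omega'\cap A)}\big].$$

*Filling.* Condition on a red configuration with no particle within distance 1 of $\Gamma$. The blue particles are then Poisson with intensity $\lambda$ on a set that contains $\Gamma$. Thus
$$\mathbb E\big[\mathbf 1_{E_2}\,e^{hN(\omega'\cap A)}\big]\le\exp\big(-\lambda|\Gamma|+\lambda(e^h-1)|A|\big).$$

Our choice of $\epsilon$ and $h_0$, together with (16), gives
$$z|S|\le\frac{\lambda\delta^dn}{8q},\qquad\lambda(e^h-1)|A|\le\frac{\lambda\delta^dn}{8q},\qquad\lambda|\Gamma|\ge\frac{\lambda\delta^dn}{2q}.$$
Combining the three steps,
$$\mathbb P(E)\le2^{qn}\exp\Big(-\frac{\lambda\delta^dn}{4q}\Big).$$

For a given $n$, there are at most $C_d^{\,n}$ choices for $A$. There are at most $m+1$ choices for $S$, since it consists of the last few layers of $A$. There are at most $2^{qn}$ choices for $\Gamma$. Therefore
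$$\nu^z(\mathcal A_{p,r})\le\sum_{n\ge r}(m+1)\Big(4^qC_d\,e^{-\lambda\delta^d/(4q)}\Big)^n\le e^{-r}$$
once $\lambda$ is large in terms of $d$. ∎

## 5 The lower bound

We now prove the lower bound in Theorem 1.1. A liquid drop filling $\Lambda$ has probability at least $e^{-CL^{d-1}}$. We show that, in equilibrium, losing that much liquid quickly is far less likely.

Use the cells of Section 4, and the two-color representation of $\mu$ with $K'=[-1,L+1]^d$.

**Occupied cells.** The uncolored configuration has density proportional to $\lambda^N2^k$, where $k$ is the number of components contained in $\Lambda$. Adding one particle lowers $k$ by at most $q$. So, given the uncolored configuration outside a cell contained in $\Lambda$, that cell is empty with probability at most $(1+\lambda\delta^d2^{-q})^{-1}$. The occupied cells therefore dominate independent site percolation, with a density that tends to 1 as $\lambda\to\infty$.

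**Blocks.** Place $n\asymp(L/\ell)^d$ disjoint *blocks* in $\Lambda$, each a cube of $\ell^d$ cells. Call a block *good* if it contains a connected set of at least $0.9\,\ell^d$ occupied cells, and *bad* otherwise. Adjacent occupied cells have the same color, so each good block is either red or blue.

We use the following result of Deuschel and Pisztora [7, Theorem 1.1]. For site percolation with density sufficiently close to 1, a cube of $\ell^d$ sites fails to contain an open cluster of at least $0.9\,\ell^d$ sites with probability at most $e^{-c\ell^{d-1}}$, for large $\ell$.

Take $\lambda$ large and $\ell=\lceil(C_0\log L)^{1/(d-1)}\rceil$, with $C_0$ large. Being bad is a decreasing event. Domination and a union bound then give, for every $k$,
$$\mathbb P(\text{at least }k\text{ blocks are bad})\le e^{-ck\ell^{d-1}}.\tag{17}$$

**The test function.** For a block $b$, let $\phi_b(\omega)$ be the fraction of its cells that contain a red particle. Let $\chi$ equal 0 on $[0,0.2]$, equal 1 on $[0.8,1]$, and be linear in between. Put
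$$F=\sum_b\chi(\phi_b).$$
A good blue block contributes 0 to $F$, and a good red block contributes 1.

A good red block contains particles of one cluster at distance at least $c\ell$ from each other. By Theorem 4.1 and (17), $\mu(F)=o(n)$. Hence
$$\mu(F>n/4)\to0.\tag{18}$$

Next, with probability at least $e^{-CL^{d-1}}$ there is no blue particle outside $\Lambda$. Conditionally on this event, the two colors are exchangeable. By (17), more than $n/3$ blocks are bad with probability at most $e^{-cL^d/\ell}$, which is negligible even after the conditioning. So with conditional probability at least $\frac12-o(1)$, at least $n/3$ blocks are good and red. Since $\mu\preceq\pi$, the event $E=\{F\ge n/3,\ N\le e^L\}$ satisfies
$$\mu(E)\ge e^{-C_1L^{d-1}}\tag{19}$$
for some constant $C_1$.

**The martingale estimate.** For the stationary process, let
$$Y_t=F(X_t)-F(X_0)-\int_0^t\mathcal LF(X_s)\,ds .$$
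This is a martingale with jumps of size at most $2\ell^{-d}$.

Call a block *mixed* if $0.1<\phi_b<0.9$. Mixed blocks are bad, and only mixed blocks can produce jumps of $F$. Each cell gains its first particle or loses its last one at rate at most $1+\lambda$. So the predictable quadratic variation $\langle Y\rangle$ grows at a rate of at most $C\ell^{-d}$ times the number of mixed blocks.

Let $k=\lceil C_2(L/\ell)^{d-1}\rceil$, with $C_2$ so large that the bound in (17) is at most $e^{-3C_1L^{d-1}}$. By stationarity and Markov's inequality, the time in $[0,t]$ during which at least $k$ blocks are mixed exceeds $tk/n$ with probability at most $ne^{-3C_1L^{d-1}}$. Outside this event,
$$\langle Y\rangle_t\le Ckt\ell^{-d}.$$

For a martingale started at 0 with jumps bounded by $a$, the Bernstein inequality [11] states that
$$\mathbb P\big(|Y_t|\ge u,\ \langle Y\rangle_t\le w\big)\le2\exp\Big(-\frac{u^2}{2(w+au)}\Big).$$
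Taking $u=n/12$, we get
$$\mathbb P(|Y_t|\ge n/12)\le ne^{-3C_1L^{d-1}}+2\exp\Big(-c\min\Big\{\frac{L^{d+1}}{\ell t},\,L^d\Big\}\Big).$$
For $t=c_1L^2/\ell$ with $c_1$ small, this is at most $e^{-2C_1L^{d-1}}$.

Following [20], let $\hat Y_t$ be the same functional of the time-reversed path. By reversibility it has the law of $Y_t$. Moreover,
$$F(X_0)-F(X_t)=\tfrac12(\hat Y_t-Y_t).$$
It follows that
$$\mathbb P\big(X_0\in E,\ F(X_t)\le n/4\big)\le2e^{-2C_1L^{d-1}}.$$
Dividing by (19), we find some $\eta\in E$ with $P_t(\eta,\{F>n/4\})=1-o(1)$. By (18), $T_{\rm mix}(L)\ge c_1L^2/\ell$. This completes the proof of Theorem 1.1. ∎

## 6 Extensions to other models

Nothing in this section is claimed as a theorem.

**Other continuum models.** The proof of Theorem 3.3 uses three features of the model. The birth rates are increasing, the interaction is invariant under continuous translations in one direction, and the logarithm of the birth rate is Lipschitz in that direction. We expect the argument to apply to other attractive point processes with these features. The static estimate would have to be checked for each model.

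**Higher temperatures.** Low temperature enters the upper bound only through Definition 3.1. We expect cluster decay to hold throughout the coexistence region. Theorem 3.2 would then give the upper bound there as well.

**The lattice.** On $\mathbb Z^d$ there are no distributions $\nu_s$ between integer shifts, so identity (7) has no direct analog. This obstacle is not merely technical. For $d\ge3$ and low temperature, flat Ising interfaces are rigid [8], and they are not expected to move at a speed proportional to a small field. A lattice version would presumably need tilted interfaces, together with an approximate form of (7) for them.

Even for the present model, we leave open the logarithm in the lower bound and the question of a uniform spectral gap for $d\ge3$.

## 7 Proofs omitted from the main text

### 7.1 Proof of Lemma 2.2

We use a weighted seminorm, as in the proof of Harris' theorem in [15]. Let $\theta=1/(8\lambda L^d)$. For bounded increasing $f$, put
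$$[f]=\sup_\eta\frac{f(\eta)-f(\emptyset)}{1+\theta N(\eta)} .$$
By (4), $X^\eta_{2t_1}$ and $X_{2t_1}^\emptyset$ differ with probability at most $\frac18+N(\eta)e^{-t_1}$. Also
$$\mathbb EN(X^\eta_{2t_1})\le N(\eta)e^{-2t_1}+\lambda L^d .$$
When the two processes differ, the difference of their $f$-values is at most $[f]\,(1+\theta N(X^\eta_{2t_1}))$. Therefore
$$P_{2t_1}f(\eta)-P_{2t_1}f(\emptyset)\le[f]\Big(\tfrac14+N(\eta)e^{-t_1}+\theta N(\eta)e^{-2t_1}\Big)\le\tfrac12[f]\big(1+\theta N(\eta)\big).$$
Here we used $e^{-t_1}\le\min\{\frac14,\frac\theta4\}$.

Thus $[P_{2kt_1}f]\le2^{-k}$ for $f\in\mathcal I$. Integrating over $\eta\sim\mu$ and using $\theta\mu(N)\le1$, we get
$$\mu(f)-P_{2kt_1}f(\emptyset)\le2^{1-k}.$$
The lemma follows because $P_tf(\emptyset)$ is nondecreasing in $t$. ∎

### 7.2 Proof of Lemma 2.3

The birth rate at $x$ depends only on the particles within distance 2 of $x$. A proposal can therefore be accepted by just one of the two processes only if they already differ within distance 2 of it.

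Suppose they differ in $V_1(p)$ at time $t$. Tracing the discrepancy backward gives a chain of proposals with marks $u\le\lambda$, decreasing times in $[0,t]$, and consecutive locations within distance 2. The chain starts in $V_1(p)$ and ends within distance 2 of an initial particle outside $V_r(p)$. It thus contains at least $j=\lfloor(r-1)/2\rfloor$ proposals.

The expected number of such chains of length $j$ starting in $V_1(p)$ is at most $(Ct)^j/j!$. This is at most $e^{-cr}$ when $r\ge C'(t+1)$ for a large enough $C'$. ∎
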